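# One scalar control suffices: exact controllability of the Navier–Stokes and Boussinesq equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the two- and three-dimensional torus, we prove small-time global exact controllability to trajectories with one scalar control supported in an arbitrary open set. For the Boussinesq system the control is a heat source. For the Navier–Stokes system it is a force of fixed direction. The only obstruction is conservation of horizontal momentum. In bounded domains with the no-slip condition, we prove the corresponding local result around every strong trajectory.

## 1. Results

Let $N\in\{2,3\}$. Let $\Omega$ be either $\mathbb T^N=\mathbb R^N/\mathbb Z^N$ or a smooth bounded connected open subset of $\mathbb R^N$. Fix a nonempty open set $\omega\subset\Omega$, a time $T>0$, and a unit vector $e$, called vertical. Consider

$$
\begin{aligned}
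&y_t-\Delta y+(y\cdot\nabla)y+\nabla p=\kappa\theta e+f_*+ve,\qquad \operatorname{div}y=0,\\
&\theta_t-\Delta\theta+y\cdot\nabla\theta=h_*+h,
\end{aligned}\tag{1.1}
$$

with $y=0$ and $\theta=0$ on $\partial\Omega$. The sources $f_*,h_*\in C^\infty([0,T]\times\overline\Omega)$ are given. We study two problems, each with one scalar control.

* **(NS)** Only the first equation is present, $\kappa=0$, and the control is $v$.
* **(BQ)** Here $\kappa=1$ and $v=0$, and the control is $h$.

Let $L^2_\sigma$ be the space of square-integrable divergence-free fields tangent to $\partial\Omega$. Put $\mathcal H=L^2_\sigma\times L^2$ and $X=\mathcal H\cap L^4$, with the $L^4$ norm. A *solution* is a mild solution $Y=(y,\theta)\in C([0,T];X)$. For (NS), omit $\theta$. A *trajectory* is a solution $\bar Y=(\bar y,\bar\theta)$ with $v=h=0$.

**Theorem A (global).** *Let $\Omega=\mathbb T^N$, and consider (NS) or (BQ). Let $\bar Y$ be a trajectory and let $Y^0=(y^0,\theta^0)\in X$ satisfy*

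$$\int_{\mathbb T^N}\big(y^0-\bar y(0)\big)\,dx\in\mathbb Re.\tag{1.2}$$

*There is a control in $C_c^\infty((0,T)\times\omega)$ for which the solution starting from $Y^0$ exists on $[0,T]$ and satisfies $Y(T)=\bar Y(T)$.*

Integrating (1.1) over the torus shows that (1.2) is necessary.

**Theorem B (no-slip).** *Let $\Omega$ be a bounded domain, and consider (NS) or (BQ). For every trajectory $\bar Y$ there is $\delta>0$ such that the same conclusion holds for all $Y^0\in X$ with $\|Y^0-\bar Y(0)\|_{L^4}\le\delta$.*

### Previous results

*Controls in all components.* Local exact controllability to trajectories is proved in [10, 16]. Global exact controllability without boundary is due to Coron–Fursikov [5] and Fursikov–Imanuvilov [13].

*$N-1$ scalar controls.* Fernández-Cara, Guerrero, Imanuvilov and Puel [11] reach general trajectories locally, under a geometric condition that requires $\omega$ to touch $\partial\Omega$. For arbitrary $\omega$, the known exact results concern targets at rest and are local in the nonlinear case. See Coron–Guerrero [6, 7], Carreño–Guerrero [3], Carreño [2], and Hernández-Santamaría [17], who obtains the cost $e^{C/T}$. For the three-dimensional Boussinesq system, [2, 11, 17] all use a force in addition to the heat source.

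*One scalar control in dimension three.* Coron and Lissy [8] proved local null controllability of (NS) by a computer-assisted argument. The linearization at rest can fail to be even approximately controllable [19].

*Large data.* Nersesyan and Rissel [22] proved global approximate controllability of (BQ) on $\mathbb T^2$ when $\omega$ is a full horizontal strip. Rissel treated channels [23]. He also obtained approximate controllability for arbitrary $\omega\subset\mathbb T^2$, with finite-dimensional controls in both equations [24].

### What is new

To my knowledge, Theorem A is the first global exact controllability result for either system with one scalar control in an arbitrary open set. For (BQ) in dimension three, even local null controllability appears to be new.

Theorem B extends the theorem of [8] from the rest state to all strong trajectories, by an independent proof. As a by-product, it answers the question about $N-1$ controls and moving targets raised in [2, Remark 2] and again in [21]. We make no claim about global controllability under the no-slip condition.

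### Method

The starting point is the key idea of Carreño [2], which builds on [3, 6]. One differentiates the adjoint system to remove the pressure and applies Carleman estimates to the derivatives, although these satisfy no boundary condition. The boundary errors are then absorbed by Stokes regularity, because the weight is smallest on the boundary.

We use this idea around an arbitrary trajectory to observe the adjoint velocity through its *symmetric gradient*. By duality, the linearized system can be controlled by a localized symmetric *stress* and a heat flux. Controls in divergence form also appear in [8].

A vertical force can create oscillations with any prescribed Reynolds stress, up to a pressure. The construction adapts a step of convex integration [9], used in the spirit of Agrachev–Sarychev [1]. It is only approximate, but it reduces an error $\delta$ to $\delta^{1+c}$ in a short time. A time iteration, as in [18, 20], then gives exact controllability. For large data we add Coron's return method [4, 5, 13].

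### A reduction

*It suffices to prove both theorems for (1.1), with $\kappa\in\{0,1\}$ and both controls $v,h\in C_c^\infty((0,T)\times\omega)$ allowed.*

For (NS), take $\kappa=0$ and discard $\theta$. For (BQ), suppose that $(y,\theta)$ solves (1.1) with $\kappa=1$ and controls $(v,h)$. Then $(y,\theta+v)$ solves it with controls

$$\big(0,\;h+v_t-\Delta v+y\cdot\nabla v\big),$$

and has the same initial and final states. The new control is smooth because $y$ is smooth for $t>0$. From now on we allow both controls.

## 2. Preliminaries

We use the following classical facts [14, 15, 25]. The Stokes semigroup is analytic on $L^2_\sigma$ and $L^4_\sigma$, and the Stokes operator has full elliptic regularity. Solutions in $C([0,T];X)$ are unique and exist locally in time. When the sources are smooth, they are smooth on $(0,T]\times\overline\Omega$.

Fix concentric balls $B_0\Subset B\Subset\omega$ of radius less than $1/8$, and take their centre as the origin. Let $\mathbb P$ be the Leray projector, and set

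$$A=(-\mathbb P\Delta,-\Delta),\qquad J(y,\theta)=(\kappa\mathbb P(\theta e),0).$$

For $\Phi=(\varphi,\psi)$, put

$$G\Phi=(D\varphi,\nabla\psi),\qquad D\varphi=\tfrac12(\nabla\varphi+\nabla\varphi^{\mathsf T}).$$

A *flux* is a pair $F=(R,S)$ consisting of a symmetric matrix field and a vector field. Define $\operatorname{Div}F$ by $\langle\operatorname{Div}F,\Phi\rangle=-\int F\cdot G\Phi$ for $\Phi\in D(A^{1/2})$. Note that $\operatorname{Div}(q\,\mathrm{Id},0)=0$ for every scalar function $q$. The nonlinear term of (1.1) is $\operatorname{Div}Q(Y,Y)$, where

$$Q(Y,Y')=\tfrac12\big(y\otimes y'+y'\otimes y,\ \theta y'+\theta'y\big).$$

Write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm and $\|\cdot\|_*$ for the norm dual to $H^1(\Omega)$. On an interval $I=[t_0,t_1]\subset[0,T]$, put $|||Z|||=\sup_I\|Z(t)\|_4$ and

$$\mathcal KF(t)=\int_{t_0}^te^{-(t-r)A}\operatorname{Div}F(r)\,dr,\qquad \mathcal JZ(t)=\int_{t_0}^te^{-(t-r)A}JZ(r)\,dr.$$

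**Lemma 2.1.** *The following hold with constants independent of $I$.*

(a) $|||\mathcal KF|||\le C\sup_I\|F\|_2^{7/8}\|F\|_*^{1/8}\le C\sup_I\|F\|_2$.

(b) *If $F_n$ is bounded in $L^\infty(I;L^2)$ and tends weakly to zero in $L^2(I\times\Omega)$, then $|||\mathcal KF_n|||\to0$.*

(c) *Let $V,E\in C(I;X)$ with $|||V|||\le M$. If $|||E|||\le c_M$, the equation*

$$Z=E+\mathcal JZ-\mathcal K\big(2Q(V,Z)+Q(Z,Z)\big)\tag{2.1}$$

*has a solution with $|||Z|||\le C_M|||E|||$. Without the term $Q(Z,Z)$, no smallness is needed.*

*Proof.* The inequality $\|Y\|_4\le C\|Y\|_2^{1/4}\|Y\|_{H^1}^{3/4}$ gives $\|e^{-tA}Y\|_4\le Ct^{-3/8}\|Y\|_2$. The bounds $\|e^{-tA}\Phi\|_{H^k}\le Ct^{-k/2}\|\Phi\|_2$ for $k=1,2$ then give, by duality,

$$\|e^{-tA}\operatorname{Div}F\|_4\le C\min\big(t^{-7/8}\|F\|_2,\ t^{-11/8}\|F\|_*\big)\le Ct^{-15/16}\|F\|_2^{7/8}\|F\|_*^{1/8}.$$

This proves (a).

The kernel $e^{-tA}\operatorname{Div}$ is integrable and norm-continuous for $t>0$, with values in the compact operators $L^2\to X$. Approximate it in $L^1$ by step functions. For a step function, (b) holds because the integrals of $F_n$ over intervals tend weakly to zero and are uniformly Lipschitz in the endpoints.

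The linear part of (2.1) is a Volterra operator with kernel bounded by $C_Mt^{-7/8}$. It is a contraction for the norm $\sup_I e^{-\lambda t}\|Z(t)\|_4$ when $\lambda$ is large. Inverting it and applying the contraction principle proves (c). ∎

## 3. Controlling the linearized system by a stress

Let $s$ be large and put

$$\tau=s^{-1/8}.$$

We work on any subinterval of $[T/2,T]$ of length $5\tau$, relabelled $[0,5\tau]$. All derivatives of $\bar Y$ are bounded on $[T/2,T]\times\overline\Omega$. Constants will be independent of $s$ and of the subinterval.

Let $\mathcal H_0=\mathcal H$ in a bounded domain. On the torus, let $\mathcal H_0$ be the mean-zero subspace of $\mathcal H$. The Korn and Poincaré inequalities give

$$\|\Phi\|_2\le C\|G\Phi\|_2\qquad\text{for }\Phi\in\mathcal H_0\cap D(A^{1/2}).\tag{3.1}$$

The linearized system

$$Z_t+AZ-JZ+2\operatorname{Div}Q(\bar Y,Z)=\operatorname{Div}F\tag{3.2}$$

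preserves $\mathcal H_0$. If $F=0$ on $[4\tau,5\tau]$, the semigroup bounds above and the singular Gronwall lemma give

$$\|Z(5\tau)\|_4\le C\tau^{-3/8}\|Z(4\tau)\|_2.\tag{3.3}$$

The adjoint system in $\mathcal H_0$, for $\Phi=(\varphi,\psi)$, is

$$
\begin{aligned}
-\varphi_t-\Delta\varphi+\nabla\pi+c(t)&=2(D\varphi)\bar y+\bar\theta\nabla\psi,\qquad\operatorname{div}\varphi=0,\\
-\psi_t-\Delta\psi&=\bar y\cdot\nabla\psi+\kappa e\cdot\varphi,
\end{aligned}\tag{3.4}
$$

with $\Phi=0$ on $\partial\Omega$. The vector $c(t)$ occurs only on the torus, where it keeps the mean of $\varphi$ equal to zero. We have

$$\langle Z(4\tau),\Phi(4\tau)\rangle=\langle Z(0),\Phi(0)\rangle-\int_0^{4\tau}\!\!\int_\Omega F\cdot G\Phi.\tag{3.5}$$

### 3.1. Regularity

The energy estimate gives $\|\Phi(t)\|_2\le C\|\Phi(t')\|_2$ for $t\le t'$. On an interval $I$, set

$$\|\Psi\|_{(j)}=\sum_{i=0}^j\|\partial_t^i\Psi\|_{L^2(I;H^{2j-2i}(\Omega))}.$$

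Suppose that $\Psi$ solves (3.4) with an added source $f$ and vanishes to sufficiently high order at the right endpoint of $I$. Then $\|\Psi\|_{(j+1)}\le C_j\|f\|_{(j)}$. For $j=0$ this is maximal $L^2$ regularity. The other cases follow by differentiating in time and using elliptic regularity. The constants do not depend on $I$, since the terminal data vanish.

If $g=g(t)$, then $g\Phi$ solves (3.4) with source $-g'\Phi$. Hence, if $g$ vanishes to sufficiently high order at the right endpoint, iteration gives

$$\|g\Phi\|_{(j)}\le C_j\|g^{(j)}\Phi\|_{L^2(I\times\Omega)}.\tag{3.6}$$

Taking $g=1$ on $[0,3\tau]$ and $g=0$ near $4\tau$, we obtain

$$\|\Phi\|_{C^n([0,3\tau]\times\overline\Omega)}\le C_ns^{C_n}\|\Phi(4\tau)\|_2.\tag{3.7}$$

### 3.2. A Carleman estimate

In a bounded domain, [12, Lemma 1.1] provides a smooth function $\eta$ that is positive in $\Omega$, vanishes on $\partial\Omega$, and has no critical point in $\overline\Omega\setminus B_0$. Extend it smoothly to a neighbourhood $\mathcal O$ of $\overline\Omega$, so small that $\eta\le0$ and $\nabla\eta\ne0$ on $\overline{\mathcal O}\setminus\Omega$.

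On the torus, take $\mathcal O=\Omega$. Let $\eta$ be a positive Morse function whose critical points have been moved into $B_0$ by a diffeomorphism.

Put $\alpha=e^{\lambda\eta}-1$. Thus $\alpha\ge0$ in $\Omega$ and $\alpha\le0$ in $\mathcal O\setminus\Omega$. We include the proof of the following classical estimates to show that they are uniform in the time interval.

**Lemma 3.1.** *Fix $\lambda$ large. Let $u\in C^2(\overline I\times\mathcal O)$ have compact support in $x$ and vanish at the endpoints of $I$. For $\epsilon\in\{0,1\}$ and large $s$, with norms in $L^2(I\times\mathcal O)$,*

$$s^{3/2}\|e^{s\alpha}u\|+s^{1/2}\|e^{s\alpha}\nabla u\|\le C\|e^{s\alpha}(\epsilon\partial_t+\Delta)u\|+e^{Cs}\|u\|_{L^2(I;H^1(B_0))},\tag{3.8}$$

$$s\|e^{s\alpha}u\|\le C\|e^{s\alpha}\nabla u\|+e^{Cs}\|u\|_{L^2(I\times B_0)}.\tag{3.9}$$

*Proof.* A spatial cutoff produces the local terms and reduces us to functions vanishing on a fixed neighbourhood of the critical points of $\eta$. Put $f=e^{s\alpha}u$. Then $e^{s\alpha}(\epsilon\partial_t+\Delta)u=P_1f+P_2f$, where

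$$P_1=\Delta+s^2|\nabla\alpha|^2,\qquad P_2=\epsilon\partial_t-2s\nabla\alpha\cdot\nabla-s\Delta\alpha.$$

Since $\langle P_1f,f_t\rangle=0$, integration by parts gives

$$2\langle P_1f,P_2f\rangle=\iint 4s\nabla^2\alpha(\nabla f,\nabla f)+4s^3\nabla^2\alpha(\nabla\alpha,\nabla\alpha)f^2-s(\Delta^2\alpha)f^2.$$

Let $M=\sup|\nabla^2\eta|$ and $\beta=(4M+1)\lambda e^{\lambda\eta}$. Then $2\langle P_1f,P_2f\rangle-s\langle P_1f,\beta f\rangle$ is at least

$$\iint\lambda e^{\lambda\eta}\Big(s|\nabla f|^2+s^3|\nabla\alpha|^2\big(4\lambda|\nabla\eta|^2-8M-1\big)f^2\Big)-Cs\|f\|^2.$$

It is also at most $\|P_1f+P_2f\|^2+Cs^2\|f\|^2$. Choosing first $\lambda$ and then $s$ large proves (3.8). Estimate (3.9) follows from

$$\iint e^{s\alpha}(\nabla u\cdot\nabla\alpha)f=-\iint\big(s|\nabla\alpha|^2+\tfrac12\Delta\alpha\big)f^2.\qquad∎$$

### 3.3. Observation of the symmetric gradient

**Proposition 3.2.** *There is $a>0$ such that, for all large $s$, every solution of (3.4) satisfies*

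$$\|\Phi(0)\|_2\le e^{as}\|G\Phi\|_{L^2((\tau,2\tau)\times B_0)}+e^{-5s}\|\Phi(4\tau)\|_2.$$

*Proof.* Normalize $\|\Phi(4\tau)\|_2=1$ and put $I=(\tau,2\tau)$. In a bounded domain, extend $\Phi$ to a function with compact support in $\mathcal O$. Use a fixed linear extension operator in $x$ that is bounded on $H^k$ for $0\le k\le6$.

Write $\mathrm{Rem}$ for any quantity bounded by

$$e^{Cs}\|G\Phi\|_{L^2(I;H^4(B_0))}+Cs^Ce^{-6s}.$$

This class is stable under multiplication by powers of $s$.

*Step 1: the time weight.* Define $L$ by $2^{-L}=e^{-6-\max\alpha}$, and set

$$g=\gamma^{Ls},\qquad\gamma(t)=\frac{16(t-\tau)(2\tau-t)}{3\tau^2}.$$

Then $g\le e^{Cs}$ on $I$, and $g\ge1$ on the middle half of $I$. Considering separately the sets $\gamma\ge1/2$ and $\gamma<1/2$, we find

$$|g^{(j)}|\le C(s/\tau)^j\gamma^{Ls-j}\le Cs^{9j/8}\big(g+2^{-Ls}\big),\qquad j\le3.\tag{3.10}$$

Put $[u]=\|ge^{s\alpha}u\|_{L^2(I\times\mathcal O)}$ and $G_k=[\nabla^kG\Phi]$. By (3.9),

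$$s^{3-k}G_k\le CG_3+\mathrm{Rem},\qquad 0\le k\le3.\tag{3.11}$$

Write $D_{ij}$ for the entries of $D\varphi$. The identity $\partial_j\partial_k\varphi_i=\partial_jD_{ik}+\partial_kD_{ij}-\partial_iD_{jk}$ shows that, pointwise,

$$C^{-1}|\nabla^kG\Phi|\le|\nabla^{k+1}\Phi|\le C|\nabla^kG\Phi|\qquad\text{for }k\ge1.\tag{3.12}$$

*Step 2: removing the pressure.* Let $\zeta_{ki}=\partial_k\varphi_i-\partial_i\varphi_k$. In $\Omega$ we have $\Delta\varphi_i=\sum_k\partial_k\zeta_{ki}$, and (3.4) gives

$$-(\partial_t+\Delta)\zeta_{ki}=\bar y\cdot\nabla\zeta_{ki}+2\sum_j\big(D_{ij}\partial_k\bar y_j-D_{kj}\partial_i\bar y_j\big)+\partial_k\bar\theta\,\partial_i\psi-\partial_i\bar\theta\,\partial_k\psi.$$

Differentiate these equations, and the equation for $\psi$, three times. By (3.12), in $\Omega$,

$$
\begin{aligned}
|(\partial_t+\Delta)\nabla^3\zeta|&\le C|\nabla^4\zeta|+C\sum_{k\le3}|\nabla^kG\Phi|,\\
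|(\partial_t+\Delta)\nabla^3\psi|&\le C\sum_{k\le3}|\nabla^kG\Phi|,\\
|\Delta\nabla^3\varphi|&\le C|\nabla^4\zeta|.
\end{aligned}
$$

Outside $\Omega$ we have $e^{s\alpha}\le1$. The weighted norms of the three left-hand sides over $I\times(\mathcal O\setminus\Omega)$ are therefore at most $C\mathcal B$, where

$$\mathcal B=\|g\Phi\|_{L^2(I;H^6(\Omega))}+\|g\Phi_t\|_{L^2(I;H^4(\Omega))}.$$

Apply (3.8) to $gu$, with $\epsilon=1$ for $u=\nabla^3\zeta$ and $u=\nabla^3\psi$, and with $\epsilon=0$ for $u=\nabla^3\varphi$. The local terms are of type $\mathrm{Rem}$ by (3.12). By (3.10) and (3.7), the term $g'u$ contributes at most $Cs^{9/8}[u]+\mathrm{Rem}$, and $Cs^{9/8}[u]$ is absorbed by $s^{3/2}[u]$. Adding the estimates and using (3.11), we get

$$s^{1/2}\big([\nabla^4\zeta]+G_3\big)\le C\big([\nabla^4\zeta]+G_3+\mathcal B\big)+\mathrm{Rem}.$$

Hence

$$s^{1/2}G_3\le C\mathcal B+\mathrm{Rem}.\tag{3.13}$$

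*Step 3: absorbing the exterior term.* We use (3.6), (3.10), (3.1), the inequality $e^{s\alpha}\ge1$ in $\Omega$, and (3.11), in that order:

$$
\begin{aligned}
\mathcal B&\le\|g\Phi\|_{(3)}+\|g'\Phi\|_{(2)}\le C\|g'''\Phi\|_{L^2(I\times\Omega)}\\
&\le Cs^{27/8}G_0+\mathrm{Rem}\le Cs^{3/8}G_3+\mathrm{Rem}.
\end{aligned}
$$

Since $3/8<1/2$, (3.13) gives $G_3\le\mathrm{Rem}$, and so $G_0\le\mathrm{Rem}$. By the energy estimate and (3.1),

$$\|\Phi(0)\|_2\le C\tau^{-1/2}G_0\le\mathrm{Rem}.$$

Finally, interpolation between $L^2(B_0)$ and $H^8(B_0)$, together with (3.7), gives

$$\|G\Phi\|_{L^2(I;H^4(B_0))}\le Cs^C\|G\Phi\|_{L^2(I\times B_0)}^{1/2}.$$

Young's inequality completes the proof. ∎

Choose cutoffs $\chi,\chi_1\in C_c^\infty((0,3\tau)\times B)$ with values in $[0,1]$, each a fixed function of $(t/\tau,x)$. We require $\chi=1$ on $(\tau,2\tau)\times B_0$ and $\chi_1=1$ on $\operatorname{supp}\chi$.

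**Corollary 3.3.** *Put $b=2a+6$. For large $s$ and every $Z^0\in\mathcal H_0$, there is a smooth flux $F$, supported in $\operatorname{supp}\chi$, such that the solution of (3.2) with $Z(0)=Z^0$ satisfies*

$$\|Z(4\tau)\|_2\le2e^{-5s}\|Z^0\|_2,\qquad\|F\|_{C^n}\le C_ns^{C_n}e^{(b-1)s}\|Z^0\|_2\quad\text{for all }n.$$

*Proof.* Identify adjoint solutions with their terminal values in $\mathcal H_0$, and consider the scalar product

$$\mathfrak a(\Phi,\Psi)=e^{2as}\iint\chi\,G\Phi\cdot G\Psi+e^{-10s}\langle\Phi(4\tau),\Psi(4\tau)\rangle.$$

Proposition 3.2 gives $\|\Psi(0)\|_2^2\le2\mathfrak a(\Psi,\Psi)$. By the Riesz theorem, there is $\Phi$ with $\mathfrak a(\Phi,\Psi)=\langle Z^0,\Psi(0)\rangle$ for all $\Psi$, and $\mathfrak a(\Phi,\Phi)\le2\|Z^0\|_2^2$. In particular, $\|\Phi(4\tau)\|_2\le2e^{5s}\|Z^0\|_2$.

Set $F=e^{2as}\chi G\Phi$. Then (3.5) gives $Z(4\tau)=e^{-10s}\Phi(4\tau)$, and (3.7) gives the bounds on $F$. ∎

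## 4. Producing a stress with a vertical force

**Lemma 4.1.** *There is $c_0\in(0,1)$ with the following property. Let $I$ be an open interval, $n\ge4$ and $\rho>0$. Let $\chi_1\in C_c^\infty(I\times B)$, and let $R$ be a smooth symmetric matrix field with $\chi_1=1$ on $\operatorname{supp}R$. Assume that*

$$|R|\le c_0\rho^2,\qquad\|R/\rho^2\|_{C^{n+2}}\le M,\qquad|\nabla_x^j\chi_1|\le M\quad(j\le n+2).$$

*For every $\mu\ge1$ there are a smooth divergence-free field $w$ of zero mean and a smooth function $v$, both supported in $\operatorname{supp}\chi_1$, such that $w_t-\Delta w-ve$ is a gradient. Moreover, with $\mathcal E=w\otimes w-\rho^2\chi_1^2\,\mathrm{Id}+R$ and $C=C(n,M)$, we have at each time*

$$\|w\|_\infty\le C\rho,\qquad\Big|\int w\cdot u\Big|\le C\rho\mu^{-j}\|u\|_{H^j}\quad(0\le j\le n),\tag{4.1}$$

$$\|\mathcal E\|_\infty\le C\rho^2,\qquad\|\mathcal E\|_*\le C\rho^2\mu^{-1}.\tag{4.2}$$

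*The force satisfies*

$$\|v\|_{C^{n-4}}\le C\rho\mu^{n-2}\|\chi_1\|_{C^n}.\tag{4.3}$$

*Proof.* Choose $d$ orthonormal bases whose vectors $\xi_1,\dots,\xi_{dN}$ satisfy $0<|e\cdot\xi_j|<1$, and such that the matrices $\xi_j\otimes\xi_j$ span the symmetric matrices. This is possible because the first condition is dense and the second is open.

We have $\mathrm{Id}=d^{-1}\sum\xi_j\otimes\xi_j$. There are also linear forms $\ell_j$ with $\Sigma=\sum\ell_j(\Sigma)\,\xi_j\otimes\xi_j$ for every symmetric $\Sigma$. Choose $c_0$ so that $|\ell_j(\Sigma)|\le1/(2d)$ when $|\Sigma|\le c_0$. The functions

$$a_j=\rho\chi_1\big(d^{-1}-\ell_j(R/\rho^2)\big)^{1/2}$$

are smooth and satisfy

$$\sum_j a_j^2\,\xi_j\otimes\xi_j=\rho^2\chi_1^2\,\mathrm{Id}-R.$$

Let $k_j$ be the unit vector in the direction of $e-(e\cdot\xi_j)\xi_j$. Then $e-(e\cdot k_j)k_j=(e\cdot\xi_j)\xi_j$. Define

$$q=-\sqrt2\sum_j\frac{a_j\cos(j\mu k_j\cdot x)}{j^2\mu^2\,(e\cdot\xi_j)},\qquad w=(\Delta q)e-\nabla\partial_eq,\qquad v=(\partial_t-\Delta)\Delta q.$$

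Then $w$ is divergence-free with zero mean, $w_t-\Delta w-ve$ is a gradient, and (4.3) holds.

The field $w$ is a finite sum of waves with frequencies $j\mu k_j$. Their amplitudes are compactly supported and are $O(\rho)$ in $C^n_x$. Integration by parts gives (4.1).

Finally, $w=w_0+O(\rho/\mu)$ uniformly, where

$$w_0=\sqrt2\sum_ja_j\xi_j\cos(j\mu k_j\cdot x).$$

The entries of $w_0\otimes w_0-\sum a_j^2\xi_j\otimes\xi_j$ are linear combinations of terms $a_ja_l\cos(\mu k\cdot x)$. Here $k=2jk_j$, or $k=jk_j\pm lk_l$ with $j\ne l$. In each case $|k|\ge1$, so one integration by parts gives (4.2). ∎

## 5. Local exact controllability

**Proposition 5.1.** *For each $m\ge1$ there are $\Lambda,s_0>0$ with the following property. Let $s\ge s_0$, and consider any subinterval of $[T/2,T]$ of length $5\tau$, relabelled $[0,5\tau]$. Suppose that*

$$Z^0:=Y(0)-\bar Y(0)\in\mathcal H_0,\qquad\|Z^0\|_4\le e^{-\Lambda s}.$$

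*Then there are $v,h\in C_c^\infty((0,5\tau)\times B)$ for which the solution of (1.1) exists on $[0,5\tau]$ and satisfies*

$$\|v\|_{C^m}+\|h\|_{C^m}+|||Y-\bar Y|||\le e^{-s},\qquad\|(Y-\bar Y)(5\tau)\|_4\le e^{-(\Lambda+1)s}.$$

*Proof.* Set

$$\mu=e^{8(b+2)s},\qquad\rho=\mu^{-m-3},\qquad\Lambda=b+16(b+2)(m+3),\qquad\delta=e^{-\Lambda s}.$$

Then

$$\rho^2=e^{bs}\delta,\qquad\rho^2\mu^{-1/8}=e^{-2s}\delta.\tag{5.1}$$

Let $F=(R,S)$ be given by Corollary 3.3. For large $s$,

$$\|F\|_{C^{m+6}}\le Cs^Ce^{-s}\rho^2\le c_0\rho^2.$$

Apply Lemma 4.1 with $n=m+4$ to obtain $w$ and $v$. The bound $M$ in that lemma is independent of $s$. Put $h=\operatorname{div}S$ and $W=(w,0)$. Then $\|v\|_{C^m}\le Cs^C\mu^{-1}$ and $\|h\|_{C^m}\le C\rho^2$.

We seek $Y=\bar Y+W+Z$. Since $W_t+AW=(\mathbb P(ve),0)$ and $JW=0$, the equation for $Z$ is (2.1) with

$$V=\bar Y+W,\qquad E=e^{-tA}Z^0+\mathcal K\big(F-2Q(\bar Y,W)-Q(W,W)\big).$$

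By (4.1), $\|Q(\bar Y,W)\|_2\le C\rho$ and $\|Q(\bar Y,W)\|_*\le C\rho/\mu$. Lemma 2.1 shows that $Z$ exists and that

$$|||Z|||\le C\big(\delta+\rho^2+\rho\mu^{-1/8}\big)\le C\rho\mu^{-1/8}.\tag{5.2}$$

This proves the first assertion.

For the second, note that $\operatorname{Div}Q(W,W)=\operatorname{Div}(\mathcal E-R,0)$. We may therefore write $Z=Z_1+Z_2+Z_3$, where the $Z_i$ solve the linear system (3.2) with initial data $Z^0,0,0$ and fluxes

$$F_1=F,\qquad F_2=-2Q(\bar Y,W),\qquad F_3=-(\mathcal E,0)-2Q(W,Z)-Q(Z,Z).$$

In the formula for $E$, only the heat part $(0,S)$ of $F$ is applied as a control, so $F$ there is to be read as $(0,S)$. The stress $R$ in $F_1$ is supplied by $-Q(W,W)$.

Corollary 3.3 gives $\|Z_1(4\tau)\|_2\le Ce^{-5s}\delta$.

The flux $F_2$ vanishes for $t\ge3\tau$. By (3.5), (3.7), and (4.1) with $j=m+4$,

$$\|Z_2(4\tau)\|_2\le Cs^C\rho\mu^{-m-4}=Cs^C\rho^2\mu^{-1}\le e^{-5s}\delta.$$

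Thus (3.3) gives $\|(Z_1+Z_2)(5\tau)\|_4\le e^{-4s}\delta$.

By Lemma 2.1, (4.2), (5.2) and (5.1),

$$|||Z_3|||\le C\rho^2\mu^{-1/8}=Ce^{-2s}\delta.$$

Since $W(5\tau)=0$, the final error is at most $e^{-s}\delta$ for large $s$. ∎

**Proposition 5.2.** *In either geometry, there is $\delta>0$ with the following property. Every $Y^0\in X$ with $\|Y^0-\bar Y(0)\|_4\le\delta$, satisfying (1.2) if $\Omega=\mathbb T^N$, can be steered to $\bar Y(T)$ by controls $v,h\in C_c^\infty((0,T)\times\omega)$.*

*Proof.* We first arrange that $(Y-\bar Y)(T/2)\in\mathcal H_0$. In a bounded domain, no control is needed. On the torus,

$$\frac d{dt}\int(\theta-\bar\theta)=\int h,\qquad\frac d{dt}\int(y-\bar y)=\Big(\kappa\int(\theta-\bar\theta)+\int v\Big)e.$$

Take $h$ and $v$ to be multiples of a fixed bump function in $C_c^\infty((0,T/2)\times B)$. By (1.2), coefficients of size $O(\delta)$ make both means vanish at time $T/2$. In both geometries, Lemma 2.1(c) gives $\|(Y-\bar Y)(T/2)\|_4\le C\delta$.

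For fixed $m$, Proposition 5.1 can be applied on consecutive intervals with parameters $s_k=(1+1/\Lambda_m)^ks$, $k\ge0$. Indeed, the error at the end of each step lies in $\mathcal H_0$ and is at most $e^{-\Lambda_ms_{k+1}}$. The errors tend to zero, and the total time is at most $C_ms^{-1/8}$.

Choose a starting value $s^{(m)}\ge\max(m,s_0(m))$ for which this total time is at most $2^{-m}T/4$. Put $\delta_m=e^{-\Lambda_ms^{(m)}}$, and choose $\delta$ with $C\delta\le\delta_1$.

Starting at time $T/2$, perform stages $m=1,2,\dots$. Stage $m$ begins with error at most $\delta_m$. It runs the above iteration from $s^{(m)}$ for finitely many steps, and at least one, until the error is at most $\delta_{m+1}$.

The stages accumulate at a time $T_*\le3T/4$. During stage $m$, the $C^m$ norms of the controls and the $L^4$ norm of $Y-\bar Y$ are at most $e^{-m}$. Hence the controls extend smoothly by zero past $T_*$, and $Y(t)\to\bar Y(T_*)$ as $t\uparrow T_*$. Setting $Y=\bar Y$ on $[T_*,T]$ completes the proof. ∎

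With the reduction in Section 1, this proves **Theorem B**.

## 6. Global controllability on the torus

Let $\Omega=\mathbb T^N$. Call a smooth vector force $f$ *admissible* on a time interval if it has compact support in the interior of that interval times $B$, and $\int f(t,x)\,dx\in\mathbb Re$ for all $t$. We first control the system approximately with an admissible force in place of $ve$. We then replace that force by a vertical one.

Let $\Gamma$ be the periodic Green function, with $\Delta\Gamma=\delta_0-1$. It is even and real-analytic away from the lattice. Near $0$, it differs from the radial fundamental solution $\Gamma_0$ by an analytic function. We have $\mathbb Pg=g-\nabla\Gamma*\operatorname{div}g$.

Write $(\mathcal C(U)u)_i=\sum_ju_j(\partial_jU_i-\partial_iU_j)$, so that

$$(U\cdot\nabla)U=\mathcal C(U)U+\tfrac12\nabla|U|^2.\tag{6.1}$$

If $U=\mathbb Pg$, then $\mathcal C(U)=\mathcal C(g)$ is supported in $\operatorname{supp}g$, and $\mathcal C(U)U$ has zero mean.

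### 6.1. The return method with no net horizontal force

**Lemma 6.1.** *There is $g\in C_c^\infty((0,1)\times B_0)^N$, with zero spatial mean, such that the flow $\Xi_t$ of $U=\mathbb Pg$ satisfies $\Xi_1=\mathrm{id}$ and every path $t\mapsto\Xi_t(x)$ meets $B$.*

*Proof.* Let $\mathcal V=\{\mathbb Pg:\ g\in C_c^\infty(B_0)^N,\ \int g=0\}$. Fix $x\notin\overline{B_0}$, and suppose that a vector $\xi$ is orthogonal to $V(x)$ for every $V\in\mathcal V$. Then $x'\mapsto\nabla^2\Gamma(x-x')\xi$ is constant on $B_0$. By analyticity, $(\nabla^2\Gamma)\xi$ is constant on $\mathbb T^N\setminus\{0\}$. The singularity at $0$ forces $\xi=0$. Thus the values $V(x)$ span $\mathbb R^N$.

By the inverse function theorem, each such $x$ is interior to its orbit under compositions of flows of fields in $\mathcal V$. The connected set $\mathbb T^N\setminus\overline{B_0}$ therefore lies in one orbit, and this orbit meets $B$.

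Consequently, every point of $\mathbb T^N$ has a neighbourhood that is carried into $B$ by a finite composition of these flows. Choose a finite cover by such neighbourhoods. Run the corresponding compositions in turn, each followed by its inverse. Reparametrize time so that each flow starts and stops smoothly. ∎

**Lemma 6.2.** *Let $t_0\in(0,T)$, and let $Y^0,Y^1\in X$ be smooth with $\int(y^1-y^0)\in\mathbb Re$. For small $\varepsilon>0$, there are an admissible force $f$ and $h\in C_c^\infty((t_0,t_0+\varepsilon)\times B)$ such that the solution with $Y(t_0)=Y^0$ exists on $[t_0,t_0+\varepsilon]$ and satisfies*

$$\|Y(t_0+\varepsilon)-Y^1\|_{H^3}\le C\varepsilon.$$

*Proof.* By Lemma 6.1, there are a finite smooth partition of unity $(\eta_l)$ and closed intervals $I_l\subset(0,1)$ of positive length such that $\Xi_t(\operatorname{supp}\eta_l)\subset B$ for $t\in I_l$. Let $\beta_l(t)$ increase smoothly from $0$ to $1$ within $I_l$, and put $\beta=\sum\beta_l(t)\eta_l(x)$. Define a field $\tilde u$, regarded as a one-form, and a function $\sigma$ by

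$$\Xi_t^*\tilde u=y^0+\beta(y^1-y^0),\qquad\sigma\circ\Xi_t=\theta^0+\beta(\theta^1-\theta^0).$$

The pair $(\tilde u,\sigma)$ equals $Y^0$ near $t=0$ and $Y^1$ near $t=1$.

Put $\mathcal Du=u_t+(U\cdot\nabla)u+\sum_ju_j\nabla U_j$. This operator maps gradients to gradients and satisfies $\partial_t(\Xi_t^*u)=\Xi_t^*\mathcal Du$. Hence $\mathcal D\tilde u$ and $h_1=\sigma_t+U\cdot\nabla\sigma$ have compact support in $(0,1)\times B$.

Fix $\chi_0\in C_c^\infty(B)$ with integral $1$. Let $c(t)$ be the horizontal part of $\int(y^0-\tilde u(t))$. It vanishes near $t=0$ and $t=1$. The field

$$u=\mathbb P(\tilde u+c\chi_0)$$

joins $y^0$ to $y^1$ and has constant horizontal mean. Up to a gradient,

$$u_t+(U\cdot\nabla)u+(u\cdot\nabla)U=f_1,\qquad\text{where }f_1=\mathcal D(\tilde u+c\chi_0)+\mathcal C(U)u.$$

The force $f_1$ is admissible, since $\int f_1=\frac d{dt}\int u\in\mathbb Re$.

Evaluate all profiles at time $(t-t_0)/\varepsilon$, and set

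$$Y_\varepsilon=(\varepsilon^{-1}U+u,\ \sigma),\qquad f=\varepsilon^{-2}\big(g_t+\mathcal C(U)U\big)+\varepsilon^{-1}(f_1-\Delta g),\qquad h=\varepsilon^{-1}h_1.$$

Then $f$ is admissible, and $Y_\varepsilon$ joins $Y^0$ to $Y^1$. It solves the system up to the residual

$$\big((u\cdot\nabla)u-\Delta u-\kappa\sigma e-f_*,\ \ u\cdot\nabla\sigma-\Delta\sigma-h_*\big),$$

which is bounded in $H^3$ independently of $\varepsilon$. The standard $H^3$ energy estimate for $r(t)=\|Y-Y_\varepsilon\|_{H^3}$ gives

$$r'\le C(\varepsilon^{-1}r+r^2+1),\qquad r(t_0)=0.$$

Gronwall's lemma and continuation give existence on $[t_0,t_0+\varepsilon]$, with $r\le C\varepsilon$. ∎

### 6.2. Producing a vertical torque

In dimension three, neither a vertical force nor a compactly supported symmetric stress exerts a torque about the vertical axis. We obtain this torque from the fact that the torus is not rotation invariant.

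**Lemma 6.3.** *Let $N=3$. There are $v_\pm\in C_c^\infty(B)$ such that $w_\pm=\mathbb P(v_\pm e)$ and $f_\pm=\mathcal C(w_\pm)w_\pm$ satisfy*

$$\int_B(e\times x)\cdot f_\pm=\pm1.$$

*Proof.* Put $\mathcal R=(e\times x)\cdot\nabla$ and $K=\partial_e^2\Gamma$, regarded as a periodic distribution on $\mathbb R^3$. For $v\in C_c^\infty(B)$ and $w=\mathbb P(ve)$,

$$\mathcal C(w)w=(w\cdot\nabla v)e-(v-K*v)\nabla v.$$

Its vertical torque is therefore $\mathcal T(v)=\int(K*v)\,\mathcal Rv$.

Put $k=\mathcal RK$. We have $\mathcal R(K*v)=k*v+K*\mathcal Rv$, and $K$ is even. Integration by parts gives

$$\mathcal T(v)=-\frac12\iint k(x-x')\,v(x)v(x')\,dx\,dx'.$$

Since $\mathcal R\partial_e^2\Gamma_0=0$, the kernel $k$ is analytic in $\{|x|<1\}$. It is even, and $k(0)=0$.

Near a lattice point $n$ with $e\times n\ne0$,

$$k(x)=(e\times n)\cdot\nabla\partial_e^2\Gamma_0(x-n)+O(1),$$

which is unbounded. Since $k$ is analytic on the connected set $\mathbb R^3\setminus\mathbb Z^3$, it cannot vanish identically on $B$.

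Choose $x_0\in B$ with $k(x_0)\ne0$. As $v$ runs through mollifications of $\delta_0\pm\delta_{x_0}$, the value $\mathcal T(v)$ tends to $\mp k(x_0)$. So $\mathcal T$ takes both signs, and scaling completes the proof. ∎

### 6.3. Replacing an admissible force

**Lemma 6.4.** *Let $Y$ be a solution on $I=[t_0,t_1]$, with heat control $h$ and an admissible force $f$ in place of $ve$. Then $Y(t_1)$ is a limit in $X$ of final states of (1.1), with the same initial state, the same $h$, and controls $v\in C_c^\infty((t_0,t_1)\times B)$.*

*Proof.* We first establish a decomposition

$$f=v_0e+\operatorname{div}R-\lambda_+^2f_+-\lambda_-^2f_-,\tag{6.2}$$

where $R$ is symmetric, $v_0$ and $R$ belong to $C_c^\infty((t_0,t_1)\times B)$, and $\lambda_\pm\in C_c^\infty(t_0,t_1)$. For $N=2$, omit all terms with index $\pm$ throughout the proof.

For $N=3$, let $m(t)=\int(e\times x)\cdot f$. Choose $\vartheta\in C_c^\infty(t_0,t_1)$ equal to $1$ on $\operatorname{supp}m$, and choose $L>\sup|m|$. Set

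$$\lambda_+=\vartheta\sqrt L,\qquad\lambda_-=\vartheta\sqrt{L+m}.$$

The force $f+\lambda_+^2f_++\lambda_-^2f_-$ is then orthogonal to horizontal translations and, if $N=3$, to $e\times x$. These span the infinitesimal rigid motions $r$ with $r\cdot e\equiv0$. We can therefore choose $v_0(t)$ in a fixed finite-dimensional subspace of $C_c^\infty(B)$, linearly in the remaining moments, so that

$$\tilde f=f+\lambda_+^2f_++\lambda_-^2f_--v_0e$$

is orthogonal to all infinitesimal rigid motions.

Bogovskii's operator [14, Section III.3] is a linear right inverse of the divergence on mean-zero functions in $C_c^\infty(B)$. It preserves compact support and smooth dependence on parameters. Use it to write $\tilde f_i=\sum_j\partial_jM_{ij}$. The matrix $\int M_{ij}=-\int x_j\tilde f_i$ is symmetric. We can thus also write

$$\tfrac12(M_{ij}-M_{ji})=\sum_k\partial_kP_{ijk},\qquad P_{ijk}=-P_{jik}.$$

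The classical Belinfante symmetrization

$$R_{ij}=\tfrac12(M_{ij}+M_{ji})+\sum_k\partial_k(P_{ikj}+P_{jki})$$

is symmetric and satisfies $\operatorname{div}R=\tilde f$. This proves (6.2).

Apply Lemma 4.1 to $R$, with a fixed cutoff $\chi_1$ and a fixed large $\rho$. Call the resulting field $w_\mu$, and set

$$\hat w_\mu=w_\mu+\sqrt2\,\lambda_+\cos(\mu t)\,w_++\sqrt2\,\lambda_-\sin(\mu t)\,w_-.$$

This field vanishes near both endpoints of $I$. On the torus, $\mathbb P$ commutes with $\Delta$. Hence $(\partial_t-\Delta)\hat w_\mu=\mathbb P(\hat v_\mu e)$ for some $\hat v_\mu\in C_c^\infty((t_0,t_1)\times B)$.

The fields $\hat w_\mu$ are uniformly bounded. By (4.1) and (4.2), as $\mu\to\infty$ we have, weakly in $L^2(I\times\mathbb T^N)$,

$$\hat w_\mu\rightharpoonup0,\qquad\hat w_\mu\otimes\hat w_\mu\rightharpoonup\Sigma:=\rho^2\chi_1^2\,\mathrm{Id}-R+\sum_\pm\lambda_\pm^2\,w_\pm\otimes w_\pm.$$

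By (6.1) and (6.2), $f=v_0e-\operatorname{div}\Sigma$ up to a gradient.

Put $W_\mu=(\hat w_\mu,0)$, and use the control $v=v_0+\hat v_\mu$. Then $Y+W_\mu+Z_\mu$ solves (1.1) provided that $Z_\mu$ solves (2.1) with

$$V=Y+W_\mu,\qquad E=\mathcal K\big((\Sigma,0)-Q(W_\mu,W_\mu)-2Q(Y,W_\mu)\big).$$

By Lemma 2.1(b) and (c), $Z_\mu$ exists for large $\mu$ and $|||Z_\mu|||\to0$. Since $W_\mu(t_1)=0$, the lemma follows. ∎

### 6.4. Proof of Theorem A

Let the solution evolve without control up to a small time $t_0\in(0,T/4)$. Both $Y(t_0)$ and $\bar Y(t_0)$ are smooth, and their velocities have the same horizontal mean by (1.2).

Apply Lemma 6.2 with target $\bar Y(t_0)$, and then Lemma 6.4. For small $\varepsilon$, we obtain smooth compactly supported controls $v,h$ such that

$$\|(Y-\bar Y)(t_0+\varepsilon)\|_4\le C\varepsilon.$$

Use no control on $[t_0+\varepsilon,T/2]$. By Lemma 2.1(c), the solution exists there, and the error at time $T/2$ is at most $C'\varepsilon$, with $C'$ independent of $\varepsilon$. The horizontal means still agree.

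For small $\varepsilon$, Proposition 5.2 on the interval $[T/2,T]$ steers the solution exactly to $\bar Y(T)$. The reduction in Section 1 then leaves a single scalar control. ∎
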